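\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\ep{\varepsilon}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\W{\mathbf{W}}

\begin{document}

\title{The Scaling Limit of the Half-Space KPZ Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Half-space KPZ equation, open KPZ equation, directed landscape, time reversal}

\begin{abstract}
We prove that the half-space KPZ equation converges under $1{:}2{:}3$ scaling to the half-space directed landscape. The result covers every Neumann parameter $A\ge -1/2$ and the whole critical window around $-1/2$, jointly in all space-time points and initial data. The main step is to show that the half-space directed landscape is determined by its behavior away from the wall and by one time-reversal identity for Brownian initial data. We then prove that the open KPZ equation on an interval has a scaling limit for all rescaled boundary parameters $u,v\in(-\infty,\infty]$. Finally, we show that the wall carries no randomness of its own: the half-space directed landscape is a measurable function of the full-space one.
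\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kardar--Parisi--Zhang (KPZ) equation
\[
\partial_t h=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\xi
\]
describes an interface driven by space-time white noise $\xi$. It is solved by setting $h=\log Z$, where $Z$ satisfies the stochastic heat equation
\begin{equation}\label{she}
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi .
\end{equation}
On the whole line the long-time behavior is understood. Wu \cite{Wu23} proved that the rescaled fundamental solution converges to the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV22}.

Much less is known on the half-line, where one imposes $\partial_xh=A$ at the origin \cite{CS18,Par19}. For narrow-wedge data at the wall and $A=-1/2$, the height at the wall has GOE Tracy--Widom fluctuations \cite{BBCW18,Par19}. Kim \cite{Kim21} bounded its lower tail, and noted that for other $A$ even the limit law was unknown. Imamura, Mucciconi and Sasamoto \cite{IMS22} then found a Pfaffian formula for this one random variable and proved the Baik--Rains transition \cite{BR01} at $A=-1/2$. Gu and Tao \cite{GT24} obtained the fluctuation exponents at stationarity. Das and Serio \cite{DS25} proved tightness of the line ensemble attached to a narrow wedge at the wall.

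The expected limit was constructed at zero temperature. Xincheng Zhang \cite{Zha24} obtained the half-space KPZ fixed point from TASEP. Dauvergne and Lingfu Zhang \cite{DZ26} obtained the half-space directed landscape from exponential last passage percolation (LPP). They list the KPZ equation among the models for which convergence is open and likely to need new ideas \cite[Section 1.1]{DZ26}. We prove this convergence.

\subsection{The half-space KPZ equation and its limit}

We write $p=(s,x)$, $q=(t,y)$ and $\tau=t-s>0$ throughout. An endpoint of the spatial domain is called a \emph{wall}.

\begin{definition}
Let $I$ be $\R$, $[0,\infty)$ or a compact interval. The \textbf{propagator} $Z(p;q)$ is the mild solution of \eqref{she} on $I$, in the variable $q$, started from $\delta_x$ at time $s$. The boundary conditions are $\partial_yZ=AZ$ at a left wall and $\partial_yZ=-BZ$ at a right wall. We set
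\[
H(p;q)=\log Z(p;q)+\frac{\tau}{24},\qquad
H^\ep(s,x;t,y)=\ep H(\ep^{-3}s,\ep^{-2}x;\ep^{-3}t,\ep^{-2}y).
\]
\end{definition}

A subscript $\R$ refers to the line. Unless we say otherwise, $Z$ and $H$ refer to the half-line. Convergence of fields means convergence in law, uniformly on compact subsets of $\{s<t\}$, walls included. For a field $L$ and a function $f$ put
\[
L_tf(y)=\sup_x\{f(x)+L(0,x;t,y)\}.
\]
The \emph{composition law} is the identity $L(p;q)=\max_z\{L(p;r,z)+L(r,z;q)\}$ for $s<r<t$.

Half-space exponential LPP has independent weights on $\{i\ge j\}$, of rate $1$ off the diagonal and rate $\alpha$ on it. Let $\cL^\rho_{\rm DZ}$ be its scaling limit from \cite[Theorem 1.1]{DZ26}. Here $\rho\in\R$ corresponds to $\alpha=\frac12-2^{-4/3}\rho n^{-1/3}$, and $\rho=-\infty$ to a fixed $\alpha>\frac12$. For $u\in(-\infty,\infty]$ we define the \emph{half-space directed landscape} in our units by
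\[
\cL^u(s,x;t,y)=2^{-1/3}\cL_{\rm DZ}^{\rho}(2^{-1/3}x,s;2^{-1/3}y,t),\qquad \rho=-2^{-1/3}u .
\]
The same change of units applied to the landscape of \cite{DOV22} defines $\cL$. We use the following known results.

\begin{proposition}\label{known}
\begin{enumerate}
\item \cite{Wu23} $H_\R^\ep\to\cL$ as $\ep\to0$.
\item \cite[Corollary 10.7]{DOV22}, \cite[Theorem 1.6]{DZ26} Let $L$ be $\cL$ or $\cL^u$, and fix $T$. There is a random $M$ with $\P(M>m)\le Ce^{-cm^{3/2}}$ such that for times in $[0,T]$,
\begin{equation}\label{dlshape}
\Big|L(p;q)+\frac{(x-y)^2}{2\tau}\Big|\le M\tau^{1/3}\log^2\Big(2+\frac{1+|x|+|y|}{\tau}\Big).
\end{equation}
\item (The characterization theorem of \cite{DZ26}.) Let $L$ be a continuous field on the half-line that satisfies the composition law and has stationary, independent increments in time. Suppose that $L_tf$ and $\cL^u_tf$ have the same law for all $t>0$ and all upper semicontinuous $f$ bounded above by a linear function. Then $L$ has the law of $\cL^u$.
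\end{enumerate}
\end{proposition}

Our main result is the following.

\begin{theorem}\label{main}
Let $A=A_\ep$ be bounded above, with $\ep^{-1}(A_\ep+\frac12)\to u\in(-\infty,\infty]$. Then
\[
H^\ep\longrightarrow\cL^u\qquad\text{as }\ep\to0 .
\]
Moreover, suppose that $f^\ep\to f$ locally uniformly, with $f^\ep$ continuous and $f^\ep(x)\le C(1+x)$. Let $h$ solve the half-space KPZ equation from $h(0,x)=\ep^{-1}f^\ep(\ep^2x)$. Then
\[
\ep h(\ep^{-3}t,\ep^{-2}y)+\ep^{-2}t/24\longrightarrow\cL^u_tf(y)
\]
locally uniformly in $t>0$ and $y\ge0$, jointly for any finite number of initial conditions.
\end{theorem}

Thus $A=-1/2$ gives $\cL^0$, and every fixed $A>-1/2$ gives $\cL^\infty$. The process $\cL^u_tf$ is the half-space KPZ fixed point. The only case left out is a fixed $A<-1/2$, where fluctuations at the wall are Gaussian of order $t^{1/2}$ \cite{IMS22}.

The proof also yields exponential bounds on both tails of $H$ at scale $\tau^{1/3}$, for all endpoints and all parameters in the theorem (Lemma \ref{box}). At $A=-1/2$ and $x=y=0$, the lower tail bounds of \cite{Kim21} are sharper.

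\subsection{A characterization by time reversal}

For finite $u$ we use no Pfaffian formula for the equation. We identify the limit from the following properties.

\begin{definition}\label{walldef}
A \textbf{wall field} is a random continuous function $L(p;q)$, $x,y\ge0$, with two properties.
\begin{enumerate}
\item[(W1)] It satisfies the composition law and has independent increments in time. Its law is invariant under time shifts and under $(s,x;t,y)\mapsto(-t,y;-s,x)$. For $x\le x'$ and $y\le y'$,
\begin{equation}\label{quad}
L(s,x;t,y')+L(s,x';t,y)\le L(s,x;t,y)+L(s,x';t,y').
\end{equation}
\item[(W2)] It can be coupled with $\cL$ so that, for each $T$, there are $C,c>0$ with
\[
\P\big(L(0,x;t,y)\ne\cL(0,x;t,y)\text{ for some }x,y\ge\delta\big)\le Ce^{-c\delta^2t^{-5/4}},\qquad t\le T,\ \delta>0 .
\]
\end{enumerate}
Let $u\in\R$, and let $h,k$ be standard Brownian motions with drifts $u,-u$, independent of the fields. Two wall fields $(L,\tilde L)$ form a \textbf{$u$-dual pair} if for every $t>0$,
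\begin{equation}\label{dual}
(h,\,L_th)\overset{d}{=}(-\tilde L_tk,\,-k)\quad\text{modulo a common additive constant.}
\end{equation}
\end{definition}

\begin{theorem}\label{char}
If $(L,\tilde L)$ is a $u$-dual pair, then $L$ has the law of $\cL^u$.
\end{theorem}

To prove this we exchange one field for another in time slabs of length $t$, as in \cite{DZ24,DZ26}. We test the exchange against Brownian data, an idea from Quastel and Sarkar \cite{QS23}. By \eqref{dual}, the past becomes a lower barrier for a Brownian path, and the future becomes an upper barrier. The exchange has a negligible effect unless both barriers come within about $t^{1/3}$ of the path at the wall. This requires three Brownian paths to start close together and avoid each other. It has measure about $t^{5/3}$, which can be summed over $1/t$ slabs.

\subsection{The open KPZ equation}

Let $H_\square$ denote the field $H$ on the interval $[0,\ep^{-2}\ell]$.

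\begin{theorem}\label{open}
Fix $\ell>0$. Let $A_\ep,B_\ep$ be bounded above, with $\ep^{-1}(A_\ep+\frac12)\to u$ and $\ep^{-1}(B_\ep+\frac12)\to v$, where $u,v\in(-\infty,\infty]$. Then $H^\ep_\square$ converges to a continuous field $\cL^{u,v}$ on $[0,\ell]$ whose law depends only on $\ell,u,v$. This field satisfies the composition law and has stationary, independent increments in time.

For finite $u,v$, the Markov process $\cL^{u,v}_tf$, taken modulo constants, preserves the law of $W+X$. Here $W$ is a Brownian motion of variance $\frac12$. The path $X$ is independent of $W$, and its density with respect to the law of $W$ is proportional to
\begin{equation}\label{stat}
\exp\big(2(u+v)\min X-2vX(\ell)\big).
\end{equation}
\end{theorem}

This constructs the KPZ fixed point on an interval for all such $u,v$, and confirms the stationary measure predicted for it by Barraquand and Le Doussal \cite{BLD22}. We build the limit from two half-space landscapes. Landscapes were patched together on a circle in \cite{ACS26}.

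\subsection{Absence of boundary noise}

Dauvergne and Zhang ask how $\cL^u$ is related to $\cL$, and suggest that the wall acts through a local time \cite[Section 1.1]{DZ26}. One might instead expect extra randomness. In critical LPP of size $n$ a geodesic should collect about $n^{2/3}$ diagonal weights, whose sum fluctuates on exactly the scale $n^{1/3}$ of the limit. We show that no such randomness survives.

\begin{theorem}\label{meas}
Let $u\in(-\infty,\infty]$. Drive the full-line equation and the half-line equations with parameters $A_\ep$ (as in Theorem \ref{main}) and $0$ by the same noise. Let $(\cL,\cL^u,\cL^\infty)$ be any joint subsequential limit. Then $\cL^u$ is almost surely a measurable function of $\cL$, and also a measurable function of $\cL^\infty$.
\end{theorem}

We do not give a formula for this function, and we do not prove that it is independent of the subsequence.

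\subsection{Outline}

Section \ref{s:main} deduces Theorem \ref{main} from Theorem \ref{char} and four propositions. These are proved in Sections \ref{s:prop}--\ref{s:local}. Theorems \ref{char}, \ref{open} and \ref{meas} are proved in Sections \ref{s:char}, \ref{s:open} and \ref{s:meas}. Constants $C,c>0$ may change from line to line, and $O(t^\infty)$ means $O(t^k)$ for every $k$ as $t\to0$.

\section{Proof of the main theorem}\label{s:main}

\begin{proposition}\label{tight}
Fix $\kappa,A_0,T>0$ and $\theta\in(0,\frac18]$. There are $C,c,\ep_0>0$ such that the following holds whenever $\ep<\ep_0$ and $-\frac12-\kappa\ep\le A\le A_0$. There is a random $M_\theta$ with $\P(M_\theta>m)\le Ce^{-cm}$ such that
\begin{equation}\label{shape}
\Big|H^\ep(p;q)+\frac{(x-y)^2}{2\tau}\Big|\le\theta\frac{(x-y)^2}{\tau}+M_\theta\,\tau^{1/4}(1+x+y)^{1/12}
\end{equation}
for all $p,q$ with times in $[-T,T]$ and $\tau\ge\ep$. The fields $H^\ep$ are tight as $\ep\to0$. Their limit points satisfy the composition law, and satisfy \eqref{shape} for all $\tau>0$.
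\end{proposition}

\begin{proposition}\label{local}
In the same setting, let $(L,\cL)$ be a limit point of $(H^\ep,H^\ep_\R)$, driven by the same noise. Let $t\le T$ and $\delta>0$. Outside an event of probability $Ce^{-c\delta^2t^{-4/3}}$, the fields $L$ and $\cL$ agree at all pairs of points of $[0,t]\times[\delta,\infty)$.
\end{proposition}

\begin{proposition}\label{burke}
Let $u\in\R$. Let $h_t,k_t$ solve the half-space KPZ equation with parameters $u-\frac12$ and $-u-\frac12$, started from Brownian motions with drifts $u$ and $-u$. Then $(h_0,h_t)\overset d=(-k_t,-k_0)$ modulo a common additive constant.
\end{proposition}

\begin{proposition}\label{lpp}
For $u\in\R$, the pair $(\cL^u,\cL^{-u})$ is $u$-dual.
\end{proposition}

\subsection{Proof of Theorem \ref{main} for finite \texorpdfstring{$u$}{u}}

Suppose that $H^\ep\to L$ along a subsequence. The rescaled solution in the theorem equals
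\[
\ep\log\int_0^\infty\exp\big(\ep^{-1}[f^\ep(x)+H^\ep(0,x;t,y)]\big)\,\ep^{-2}dx .
\]
By \eqref{shape} large $x$ is negligible, so Laplace's method gives convergence to $L_tf(y)$. Thus the second assertion follows from the first, for every $u$.

Now let $u$ be finite. Pass to a subsequence along which the fields with parameters $A_\ep$ and $-1-A_\ep$ converge to $L$ and $\tilde L$. They satisfy (W1), by Proposition \ref{tight} and the properties in Section \ref{s:first}. They satisfy (W2) by Proposition \ref{local}. By the previous paragraph, Proposition \ref{burke} passes to the limit and gives \eqref{dual}. Theorem \ref{char} shows that $L$ has the law of $\cL^u$. \qed

\subsection{Proof of Theorem \ref{main} for \texorpdfstring{$u=\infty$}{infinite u}}

Put $a=A+\frac12>0$. By \cite[Theorem 1.3]{IMS22},
\[
\E\exp\big(-e^{H(0,0;\tau,0)-r}\big)=\mathrm{Pf}\left[J-\begin{pmatrix}\mathsf K&-\partial_y\mathsf K\\-\partial_x\mathsf K&\partial_x\partial_y\mathsf K\end{pmatrix}\right]_{L^2(r,\infty)},
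\]
where
\[
\mathsf K(x,y)=\iint e^{\tau(z^3+w^3)/6-zx-wy}\,\frac{\Gamma(a-z)\Gamma(a-w)}{\Gamma(a+z)\Gamma(a+w)}\,\Gamma(2z)\Gamma(2w)\frac{\sin\pi(z-w)}{\sin\pi(z+w)}\frac{dz\,dw}{(2\pi i)^2}.
\]
The contours are vertical lines with real part in $(0,\min(a,\frac12))$. A factor $2$ in the convention for $\delta_0$ has no effect after scaling.

Replace $\tau$ by $\ep^{-3}\tau$, divide $r,x,y$ by $\ep$, and substitute $\ep z,\ep w$ for $z,w$, with $\Re z=\Re w=1$. Suppose that $a$ is bounded and $a/\ep\to\infty$. The factor after the exponential, including the Jacobian, then tends to $(z-w)/(4zw(z+w))$ and is bounded by $Ce^{C(|z|+|w|)}$. The cubic term has Gaussian decay on the contours. So the rescaled kernel and its derivatives converge, and are bounded by $Ce^{-x-y}$. By Hadamard's bound the Pfaffian converges. Hence the limit law of $H^\ep(s,0;t,0)$ is the same for all bounded sequences $A_\ep$ with $u=\infty$.

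Fix $A_0\ge\max(0,\sup A_\ep)$. Let $(L,L')$ be a joint limit point for the parameters $A_\ep$ and $A_0$. By Lemma \ref{lattice}(2) below,
\begin{equation}\label{sandwich}
0\le(L-L')(s,x;t,y)\le(L-L')(s,0;t,0).
\end{equation}
The two terms on the right have the same law, so $L=L'$. It therefore suffices to identify the limit for one sequence $A_\ep$.

We claim that $\cL^u\to\cL^\infty$ as $u\to\infty$. Couple the LPP models by taking diagonal weights $E_i/\alpha$. Replacing two geodesics by their left and right envelopes gives \eqref{sandwich} for joint limits $(\cL^u,\cL^\infty)$. The laws at $(s,0;t,0)$ are the Baik--Rains crossover law and the GSE law \cite{BBCS18}, and the first tends to the second as $u\to\infty$ \cite{BR01}. This proves the claim. By the finite case, $H^\ep\to\cL^\infty$ if $\ep^{-1}(A_\ep+\frac12)$ tends to infinity slowly enough. \qed

\section{The Robin propagator}\label{s:prop}

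In this section and the next, variables are unscaled unless a superscript $\ep$ appears. The parameter $A$ stays in a bounded set, and we put
\[
K(p;q)=H(p;q)+\frac{(x-y)^2}{2\tau}.
\]
We write $X\preceq a$ if $\P(X>ma)\le Ce^{-cm}$ for all $m\ge1$, with constants that do not depend on the space-time points or scales involved. This relation is preserved by averages, and by sums and maxima of boundedly many terms.

\subsection{Basic properties}\label{s:first}

The following facts are standard. See \cite{AJRS22} for the line, \cite{GT24} for the half-line and \cite{Par22} for the interval.

The propagator is continuous and positive, and $Z(p;q)=\int Z(p;r,z)Z(r,z;q)\,dz$. It depends only on the noise during $[s,t]$. Its law is invariant under time shifts and time reversal. It defines a Markovian \emph{polymer measure} $Q_{p,q}$ on continuous paths $\gamma$ from $p$ to $q$.

For a relatively open interval $J\subset I$, put $Z^J(p;q)=Z(p;q)\,Q_{p,q}(\gamma\subset J)$. This is the propagator with Dirichlet conditions at those ends of $J$ that do not belong to $J$. It depends only on the noise in $J$ and on the walls that $J$ contains. Its mean is the corresponding heat kernel.

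\begin{lemma}\label{lattice}
Fix $s<t$ and omit them from the notation.
\begin{enumerate}
\item Let $J_1\wedge J_2=\{a\wedge b:a\in J_1,b\in J_2\}$, and define $J_1\vee J_2$ likewise. Then
\[
Z^{J_1}(x_1;y_1)Z^{J_2}(x_2;y_2)\le Z^{J_1\wedge J_2}(x_1\wedge x_2;y_1\wedge y_2)\,Z^{J_1\vee J_2}(x_1\vee x_2;y_1\vee y_2).
\]
In particular $H$ satisfies \eqref{quad}, and $Q_{p,q}(\min\gamma>w)$ and $Q_{p,q}(\max\gamma\ge w)$ are nondecreasing in $x$ and $y$.
\item On the half-line, $Z=Z_A$ is nonincreasing and log-convex in $A$. For $A\le A'$, the ratio $Z_A/Z_{A'}$ is nonincreasing in $x$ and $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Mollify the noise in space. Then $Z^J$ is a limit of Trotter products
\[
\int\prod_iP_{\tau/n}(z_{i-1},z_i)\,w_i(z_i)\mathbf 1_{z_i\in J}\,dz
\]
with positive weights $w_i$. The Robin heat kernel $P$ is totally positive, by the Karlin--McGregor formula. So (1) is an instance of the four functions theorem \cite{KR80}.

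Raising $A$ to $A'$ amounts to adding the potential $-\frac k2(A'-A)\mathbf 1_{[0,1/k]}$ and letting $k\to\infty$. This potential is nonpositive, linear in $A'$ and nondecreasing in space. These three facts give the three assertions of (2), the last again by the four functions theorem. Finally, the mollified propagators converge in $L^2$.
\end{proof}

The tail bounds of Corwin and Ghosal \cite{CG20a,CG20b}, together with shear invariance, give
\begin{equation}\label{cg}
|K_\R(p;q)|\preceq\tau^{1/3},\qquad\tau\ge1 .
\end{equation}
They also show that $Z_\R$ has all negative moments. For a two-sided Brownian motion $W$, \cite[Theorem 1.14]{CG20b} gives
\begin{equation}\label{cgb}
\sup_{t\ge1}\E\Big(\int_\R e^{W(x)+H_\R(0,x;t,0)}dx\Big)^{t^{-1/3}}<\infty .
\end{equation}

\begin{lemma}\label{micro}
Fix $\tau_0,k\ge1$. On the half-line, for durations in $[1,\tau_0]$,
\[
\|e^{\pm K(p;q)}\|_k\le C,\qquad\|Z(p;q)-Z(p';q')\|_k\le C(|p-p'|+|q-q'|)^{1/5}.
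\]
\end{lemma}

\begin{proof}
With $\mathsf p$ the Gaussian kernel, the Robin kernel is
\begin{equation}\label{robin}
\mathsf p_\tau(x-y)+\mathsf p_\tau(x+y)-2A\int_0^\infty e^{-Az}\mathsf p_\tau(x+y+z)\,dz\le\mathsf p_\tau(x-y)+C\mathsf p_\tau(x+y)
\end{equation}
for $\tau\le\tau_0$. The positive moments and the H\"older bound follow from the usual chaos estimates (see \cite{Par19,GT24}).

For negative moments, first let $A=0$. Then $Z\ge Z_{\rm sym}$, the propagator on $\R$ with noise $\xi(t,|x|)$. If $\xi'$ is an independent copy of $\xi$, then $\xi(t,|x|)+\mathrm{sgn}(x)\xi'(t,|x|)$ is $\sqrt2$ times a white noise on $\R$. Its propagator $\hat Z$ satisfies $Z_{\rm sym}=\E[\hat Z\mid\xi]$, so Jensen's inequality gives $\E Z^{-k}\le\E\hat Z^{-k}$. This is the required bound. For other $A$, use $Z_A^{-1}\le Z_{-A}Z_0^{-2}$, which follows from log-convexity.
\end{proof}

\begin{lemma}\label{trans}
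On the line, let $\bar\gamma$ be the straight path from $p$ to $q$. For $\tau\ge1$,
\[
\E\, Q_{p,q}\big(\|\gamma-\bar\gamma\|_\infty\ge m\tau^{2/3}\big)\le Ce^{-cm^2}.
\]
\end{lemma}

\begin{proof}
By shear invariance take $x=y=0$. Let $X=\gamma(r')-\gamma(r)$, and let $\sigma^2\le|r'-r|$ be its variance for a Brownian bridge. Tilting the bridge by $e^{\lambda X}$ shifts it by a deterministic path, and white noise is invariant under such a shift. Hence
\[
Z':=e^{-\lambda^2\sigma^2/2}Z_\R(p;q)\int e^{\lambda X}dQ_{p,q}
\]
has the law of $Z_\R(p;q)$. Taking $\lambda=a/\sigma^2$ gives $Q_{p,q}(X>a)\le e^{-a^2/2\sigma^2}Z'/Z_\R(p;q)$. By \eqref{cg},
\[
\E\,Q_{p,q}\big(|X|>m\tau^{1/6}|r'-r|^{1/2}\big)\le Ce^{-cm^2}.
\]
Dudley's chaining bound for sub-Gaussian increments finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{burke}}

Consider half-line ASEP with right and left jump rates $r_+,r_-$. Particles enter at rate $r_+\varrho$ and leave at rate $r_-(1-\varrho)$. The Bernoulli measure of density $\varrho$ is stationary. The time-reversed process has the same description with $r_+$ and $r_-$ exchanged. One checks this on a finite segment with a second reservoir of density $\varrho$, and lets its length grow.

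Exchanging particles and holes restores the original jump rates, replaces $\varrho$ by $1-\varrho$, and negates the height function. So the asserted identity holds for the ASEP heights with densities $\varrho$ and $1-\varrho$. Adding the same multiple of time to both heights does not affect it.

Now take $r_\pm=\frac12e^{\pm\sqrt\eta}$, and define $\varrho(A)$ by
\[
2\varrho(A)-1=\frac{\cosh\sqrt\eta-1+A\eta}{\sinh\sqrt\eta}.
\]
By \cite[Theorem 1.1]{Par19}, as $\eta\to0$ the rescaled height from near-equilibrium data converges to the half-space KPZ equation with parameter $A$. Bernoulli data of density $\varrho(A)$ converge to Brownian motion with drift $A+\frac12$.

We have $1-\varrho(A)=\varrho(A'_\eta)$ with $A'_\eta\to-1-A$. In the basic coupling the height is monotone in the reservoir density. We may therefore squeeze the second process between those with the fixed parameters $-1-A\pm\zeta$ and the same initial data. The solution of \eqref{she} is continuous in $A$. Letting $\eta\to0$ and then $\zeta\to0$ proves the proposition. \qed

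\section{Proof of Proposition \ref{tight}}\label{s:tight}

\subsection{The lower bound}

\begin{lemma}\label{lower}
For $\tau\ge1$, we have $-K(p;q)\preceq\tau^{1/3}$.
\end{lemma}

\begin{proof}
By Lemma \ref{micro} assume $\tau\ge8$. Choose $n$ with $2^{-n}\tau\in[1,2)$. Cut $[s,t]$ at the times $s+2^{-k}\tau$ and $t-2^{-k}\tau$, $1\le k\le n$. At a cut time $r$ with index $k$, choose a point in
\[
\bar\gamma(r)+\sqrt m\,2^{-3k/5}\tau^{2/3}+[0,1].
\]
The offsets from $\bar\gamma$ vanish at $s$ and $t$, so the cross terms cancel in the sum of parabolas. Every choice of points therefore satisfies
\[
\sum\frac{(\Delta z)^2}{2\Delta r}\le\frac{(x-y)^2}{2\tau}+Cm\tau^{1/3}.
\]

Consider a step of duration $\sigma=2^{-k}\tau$ other than the first and last. Its endpoints are at least $\sqrt m\,2^{k/15}\sigma^{2/3}$ from the wall. Apply Lemma \ref{trans} and \eqref{cg}. Outside an event of probability $C\exp(-cm2^{2k/15})$, this step has
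\[
Z\ge Z^{(0,\infty)}\ge\tfrac12Z_\R,\qquad K_\R\ge-m2^{-k/5}\tau^{1/3}.
\]
Lemma \ref{micro} handles the first and last steps. So for each fixed choice of points, with probability at least $1-Ce^{-cm}$, the values of $H$ along the steps sum to at least $-(x-y)^2/2\tau-Cm\tau^{1/3}$.

By Markov's inequality, this holds for at least half of the unit cube of choices, with probability at least $1-2Ce^{-cm}$. Integrating over the cube proves the lemma.
\end{proof}

\subsection{A Harnack inequality}

The next lemma uses a tree construction like those of \cite{BSS14}. For $\sigma\ge1$ let $B(r,z)=[r,r+\sigma]\times[z,z+\sigma^{2/3}]$.

\begin{lemma}\label{harnack}
Let $Y$ be the supremum of $H(p;q)-H(p;q')$ over $q\in B(r,z)$, $q'\in B(r+100\sigma,z')$ and all $p$ with $s\le r-2$. Then $Y-(z-z')^2/\sigma\preceq\sigma^{1/3}$.
\end{lemma}

By time reversal, the same bound applies when the starting point is moved backwards.

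\begin{proof}
For integers $n$ and $j\ge0$, let $X_{n,j}$ be the supremum of $H(p;q)-H(p;q')$ over $s\le n-1$, $q\in[n,n+1]\times[j,j+1]$ and $q'\in[n+20,n+21]\times[j,j+1]$. We claim that $X_{n,j}\preceq1$.

By the convolution identity it suffices to take $p=(n-1,w)$. Restrict to $w\in[i,i+1]$ and put $d=|i-j|$. Interpolate between the two bounds of Lemma \ref{micro}, and apply Kolmogorov's criterion to $Z$ and to $1/Z$. This gives
\[
\|\sup Z(p;q)\|_2\le Ce^{-(d-1)_+^2/8},\qquad\|\sup Z(p;q')^{-1}\|_2\le Ce^{(d+1)^2/21}.
\]
The product is summable in $i$, so $\E e^{X_{n,j}}\le C$. This proves the claim.

Let $e(n,j)=\{n\}\times[j,j+1]$. When such a segment appears as an argument of $H$, we average over it. Jensen's inequality gives
\begin{equation}\label{jensen}
H(p;e')\ge H(p;e)+H(e;e').
\end{equation}
Suppose that $q,q'$ lie in the unit squares with corners $(n,j),(n',j')$. Put $e_0=e(n+20,j)$ and $e_0'=e(n'-20,j')$. Then
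\[
H(p;q)-H(p;q')\le X_{n,j}+X_{n'-20,j'}-H(e_0;e_0').
\]
Let $8^N\le\sigma<8^{N+1}$. For $1\le k\le N$ put
\[
e_k=e\big(8^k(\lfloor8^{-k}(n+20)\rfloor+2),\ 4^k\lfloor4^{-k}j\rfloor\big),
\]
and define $e_k'$ from $e_0'$ in the same way, backwards in time. By \eqref{jensen}, $H(e_0;e'_0)$ is at least the sum of $H$ along the chain $e_0,\dots,e_N,e_N',\dots,e_0'$.

The link $(e_k,e_{k+1})$ has duration of order $8^k$ and displacement $O(4^k)$. So $-H(e_k;e_{k+1})\preceq2^k$ by Lemma \ref{lower}. As $q$ varies there are at most $C32^{N-k}$ such links. A union bound with thresholds $2^k(m+C(N-k))$ shows that the worst total loss on these links is $\preceq2^N$. The same applies to the primed links and to the variables $X$.

The middle link has boundedly many possible positions, and duration between $50\sigma$ and $102\sigma$. By Lemma \ref{lower} it satisfies $-H(e_N;e_N')-(z-z')^2/\sigma\preceq\sigma^{1/3}$.
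\end{proof}

\subsection{The upper bound}

The first step below is a version of the exponential moment identity of Rains and of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS20}.

\begin{lemma}\label{upper}
Fix $\kappa,\theta>0$. If $\tau\ge2$ and $A+\frac12\ge-\kappa\tau^{-1/3}$, then $K(p;q)-\theta(x-y)^2/\tau\preceq\tau^{1/3}$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Put $t_1=201\tau$. We show that
\begin{equation}\label{wallup}
\min_{x\in[0,1]}H(0,x;t_1,0)\preceq\tau^{1/3}.
\end{equation}
By monotonicity, assume $u:=A+\frac12=-\kappa\tau^{-1/3}$. Let $h,k$ be as in Proposition \ref{burke}, with $t/24$ added and $h_0(0)=k_0(0)=0$. With $\lambda=\frac12t_1^{-1/3}$ and $R\ge1$, that proposition gives
\[
\E e^{\lambda(h_{t_1}(0)-h_0(R))}=\E e^{\lambda k_{t_1}(R)} .
\]
Use $e^{-\lambda h_0(R)}$ and $e^{\lambda k_0(R)}$ as Girsanov weights. They have the same mean, so
\begin{equation}\label{ejs}
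\E^*e^{\lambda h_{t_1}(0)}=\E^*e^{\lambda(k_{t_1}(R)-k_0(R))},
\end{equation}
where $h_0$ and $k_0$ now have drifts $u-\lambda$ and $\lambda-u$ on $[0,R]$.

The left side is at least $c\,\E\exp(\lambda\min_{x\le1}H(0,x;t_1,0))$. On the right side, $k_0(R+x)-k_0(R)\le W(x)-ux$ for a two-sided Brownian motion $W$. Also $Z\le Z_\R+(Z-Z^{(0,\infty)})$. By \eqref{robin}, the contribution of the last term tends to zero in $L^1$ as $R\to\infty$. Since $\lambda<1$, the upper limit of the right side of \eqref{ejs} is at most
\[
\E\Big(\int_\R e^{W(x)-ux+H_\R(0,x;t_1,0)}dx\Big)^\lambda .
\]
By shear invariance, this integral is $e^{u^2t_1/2+W(-ut_1)}$ times a copy of the integral in \eqref{cgb}. The Cauchy--Schwarz inequality bounds the expectation by $C$. This proves \eqref{wallup}.

\emph{Step 2.} Apply Lemma \ref{harnack} with $\sigma=\tau$ at both ends. With \eqref{wallup} it gives
\begin{equation}\label{crude}
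H(p;q)-(x^2+y^2)/\tau\preceq\tau^{1/3}.
\end{equation}

\emph{Step 3.} Let $w=\sqrt m\,\tau^{2/3}$ and omit the times. Lemma \ref{lattice}(1) gives
\[
Z(x;y)\,Z^{(0,\infty)}(w;w)\le Z(x\wedge w;y\wedge w)\,Z_\R(x\vee w;y\vee w).
\]
By Lemma \ref{trans}, $Z^{(0,\infty)}(w;w)\ge\frac12Z_\R(w;w)$ with probability at least $1-Ce^{-cm}$. Note that $(x\vee w-y\vee w)^2\ge(x-y)^2-2w|x-y|$. So by \eqref{cg} and \eqref{crude}, with probability at least $1-Ce^{-cm}$,
\[
K(p;q)\le Cm\tau^{1/3}+\frac{w|x-y|}\tau\le\theta\frac{(x-y)^2}\tau+(C+\theta^{-1})m\tau^{1/3}.\qedhere
\]
\end{proof}

\subsection{Uniform bounds and tightness}

\begin{lemma}\label{box}
Fix $\kappa,\theta>0$. There is $\sigma_0$ such that the following holds for $\sigma\ge\sigma_0$ and $A+\frac12\ge-\kappa\sigma^{-1/3}$. Let $s$ range over an interval of length $\sigma$, let $\tau$ range over $[\sigma,2\sigma]$, and let $x,y$ range over intervals of length $\sigma^{2/3}$. Then
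\[
\sup\big\{|K(p;q)|-\theta(x-y)^2/\tau\big\}\preceq\sigma^{1/3}.
\]
\end{lemma}

\begin{proof}
Assume $\theta\le1$. Cover the ranges of $p$ and $q$ by boundedly many boxes of scale $\sigma'=10^{-4}\theta\sigma$. On each pair of boxes, Lemma \ref{harnack} bounds $H(p;q)$ from above by its value at one fixed pair of points, moved outwards in time by at most $101\sigma'$ each. It bounds $H(p;q)$ from below by its value at a fixed pair moved inwards. The errors are $\preceq\sigma^{1/3}$. These moves change the parabola by at most $\frac\theta2(x-y)^2/\tau+C\sigma^{1/3}$. Now apply Lemma \ref{lower}, and Lemma \ref{upper} with $\theta/8$, at the fixed pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tight}]
We return to scaled variables. For each dyadic $\sigma\in[\ep/2,2T]$, divide the pairs $(p,q)$ into the boxes of Lemma \ref{box}. On a box with $x\approx j\sigma^{2/3}$ and $y\approx k\sigma^{2/3}$, use the threshold
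\[
m\sigma^{-1/12}\big(1+(j+k)\sigma^{2/3}\big)^{1/12}\ge cm\big(\sigma^{-1/12}+(j+k)^{1/12}\big).
\]
The failure probabilities sum to at most $Ce^{-cm}$. This proves \eqref{shape}.

For tightness, let $(p,q)$ range over a compact set, and work on the event $\{M_{1/8}\le M,\ M_\theta\le M'\}$. Let $\sigma$ be small and $r=t-\sigma$. Then
\begin{equation}\label{ck}
e^{H^\ep(p;q)/\ep}=\ep^{-2}\int\exp\big(\ep^{-1}[H^\ep(p;r,z)+H^\ep(r,z;q)]\big)\,dz .
\end{equation}
There is $C_M$, independent of $\sigma$ and $\theta$, such that
\begin{equation}\label{apriori}
|H^\ep(p;q)|\le C_M,\qquad H^\ep(p;r,z)+H^\ep(r,z;q)\le C_M-(z-y)^2/8\sigma .
\end{equation}
So for small $\ep$, the region $(z-y)^2\le24C_M\sigma$ carries at least half of the integral.

Let $|q'-q|\le\sigma^2$. In that region, \eqref{shape} gives
\[
|H^\ep(r,z;q)-H^\ep(r,z;q')|\le50\theta C_M+o_\sigma(1).
\]
Hence $H^\ep(p;q')\ge H^\ep(p;q)-\ep\log2-50\theta C_M-o_\sigma(1)$. We may exchange $q$ and $q'$, and argue in the same way for $p$. Choosing $M,\theta,M',\sigma$ in this order proves asymptotic equicontinuity in probability, and hence tightness. Laplace's method in \eqref{ck} gives the composition law in the limit.
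\end{proof}

\section{Proofs of Propositions \ref{local} and \ref{lpp}}\label{s:local}

\subsection{Proof of Proposition \ref{local}}

For related comparisons in discrete models, see \cite{Zha26}. Work in scaled variables, in any of our domains $I$. For $J=(w-\delta,w+\delta)\subset I$, define
\[
\beta_I=\beta_I(t,w,\delta)=Q_{(0,w),(t,w)}(\gamma\subset J).
\]
Condition this polymer on its positions at two intermediate times, and use the monotonicity in Lemma \ref{lattice}(1). For all $p,q$ with times in $[0,t]$, this gives
\begin{equation}\label{barrier}
\begin{aligned}
Z^{I\cap(w-\delta,\infty)}(p;q)&\ge\beta_IZ(p;q)&&\text{if }x,y\ge w+\delta,\\
Z^{I\cap(-\infty,w+\delta)}(p;q)&\ge\beta_IZ(p;q)&&\text{if }x,y\le w-\delta .
\end{aligned}
\end{equation}

\begin{lemma}\label{barprob}
Let the wall parameters be as in Proposition \ref{tight}, and let $t\le T$. On the line, half-line or interval,
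\[
\limsup_{\ep\to0}\P(\beta_I<\tfrac14)\le Ce^{-c\delta^2t^{-4/3}}.
\]
\end{lemma}

\begin{proof}
For the line and half-line we prove this with $\frac12$ in place of $\frac14$. On the line it follows from Lemma \ref{trans}.

On the half-line, use unscaled variables. Then $t\to\infty$ with $m=\delta t^{-2/3}$ fixed, and we may assume $m$ is large. Apply Lemma \ref{box} with $\theta=\frac18$. Take a union bound over dyadic durations and over boxes at distance at least $\delta/2$ from $w$. With probability at least $1-Ce^{-cm^2}$,
\[
H(0,w;r,z)\le-\frac{(z-w)^2}{4r},\qquad H(r,z;t,w)\le-\frac{(z-w)^2}{4(t-r)},\qquad H(0,w;t,w)\ge-\frac{\delta^2}{8t}
\]
for all $r\in[\sigma_0,t-\sigma_0]$ and $|z-w|\ge\delta/2$. On this event,
\[
Q(|\gamma(r)-w|\ge\delta/2)\le C\sqrt t\,e^{-\delta^2/8t}=o(1/t).
\]

Cut $[0,t]$ into steps with durations in $[\sigma_0,2\sigma_0]$. It remains to bound the chance of leaving $J$ during a step whose endpoints are within $\delta/2$ of $w$. By monotonicity it suffices to treat a step from $w\pm\delta/2$ to itself that reaches $w\pm\delta$. This probability has the form $(Z-Z^{J'})/Z$. It is at most its own square root, so its mean is at most
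\[
\big(\E[Z-Z^{J'}]\;\E Z^{-1}\big)^{1/2}\le Ce^{-c\delta^2}=o(1/t).
\]
This proves the half-line case.

For the interval, Lemma \ref{lattice}(1) gives $Z_\square Z^J\le Z^{[0,w+\delta)}Z^{(w-\delta,\ell]}$ at $x=y=w$. Each factor on the right is at most the propagator of the corresponding half-line. Hence $\beta_{[0,\ell]}\ge\beta_{[0,\infty)}\beta_{(-\infty,\ell]}$.
\end{proof}

To prove the proposition, take $J=(0,\delta)$ on both the line and the half-line. When both values of $\beta_I$ are at least $\frac14$, \eqref{barrier} shows that $Z$ and $Z_\R$ are within a factor $4$ of $Z^{(0,\infty)}$ for all $x,y\ge\delta$. So $|H^\ep-H^\ep_\R|\le\ep\log4$ there. The claim passes to the limit. \qed

\subsection{Proof of Proposition \ref{lpp}}

The composition law is \cite[Proposition 1.7]{DZ26}. The rest of (W1) is inherited from LPP, where time reversal is the reflection $(i,j)\mapsto(-j,-i)$.

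For (W2), give half-space and full-space LPP the same weights on $\{i>j\}$, and take a joint limit $(\cL^u,\cL)$. Geodesics converge in both models \cite{DV21}, \cite[Theorem 1.10]{DZ26}. Suppose that neither limiting geodesic from $(0,\delta)$ to $(t,\delta)$ meets the wall. Then the lattice geodesics eventually avoid the diagonal. By ordering, so do all geodesics to their right. Hence the two fields agree at $(0,x;t,y)$ for $x,y\ge\delta$.

If one of the two geodesics meets the wall, then \eqref{dlshape} forces
\begin{equation}\label{Mbig}
M\ge c\,\delta^2t^{-5/4}/\log^2(2+\delta).
\end{equation}
For $t\le T$ this has probability at most $C\exp(-c\delta^2t^{-5/4})$.

The identity \eqref{dual} comes from the Burke property \cite{BCS06,BFO20}. On $\{0\le j\le i\}$, let $G(i,j)$ be the passage time from the initial data $G(\cdot,0)$, a random walk with exponential steps of rate $1-\alpha$. Build $G$ one face at a time.

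A square face receives a horizontal increment $U$ of rate $1-\alpha$, a vertical increment $V$ of rate $\alpha$, and a weight $X$ of rate $1$. It returns
\[
X+(U-V)_+,\qquad X+(V-U)_+,\qquad U\wedge V,
\]
which are again independent with these three rates. Assign the last to the lower left corner as a dual weight. A triangular face at the diagonal returns its weight, of rate $\alpha$, as a vertical increment. Its incoming horizontal increment, of rate $1-\alpha$, is the dual diagonal weight.

By induction, on $\{0\le j\le i\le N\}$ the dual weights and the increments on the column $i=N$ are independent. Therefore $G(N,N)-G(N-j,N-i)$ is the same model with $1-\alpha$ in place of $\alpha$.

After rescaling, the initial walk converges to a Brownian motion $h$ with drift $u$. Also $G$ converges to $\cL^u_th(y)$, locally uniformly in $t>0$, provided that the exit points from row $0$ are tight. To see that they are, use the stationary quadrant model with the same weights on $\{i>j\}$. Its geodesic to a later point far to the right has a tight exit point and tight transversal fluctuations \cite{BCS06,DV21}. With high probability it avoids the diagonal after the origin and passes to the right of our endpoints. The half-space geodesics then cannot cross it, by uniqueness of geodesics.

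Finally, take $N$ to correspond to the scaled time $t+2$, and compare the two models at times $1$ and $t+1$. The reflection shifts scaled times by $o(1)$. By stationarity, the limit is \eqref{dual}. \qed

\section{Proof of Theorem \ref{char}}\label{s:char}

Fix $T>0$, and write $\|f\|=\sup_{[0,1]}|f|$. By \eqref{dual}, $L_th$ is a Brownian motion with drift $u$, up to an additive constant. The pair $(\tilde L,L)$ is $(-u)$-dual, so the next two lemmas also apply to $\tilde L$. We abbreviate $L(0,x;t,y)$ to $L(x;y)$.

\subsection{Localization}

\begin{lemma}\label{loc}
For $t\le T$ and $\delta>0$, the following hold outside an event of probability $Ce^{-c\delta^2t^{-5/4}}$.
\begin{enumerate}
\item For all $y\ge2\delta$, the supremum defining $L_th(y)$ may be restricted to $x\ge\delta$, and there $L=\cL$.
\item For all $y\le\delta$, it may be restricted to $x\le2\delta$. This also holds if $h$ has any bounded deterministic drift.
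\end{enumerate}
If $h(0)=0$, then $\sup_{t\le T}\E\|L_th\|^2<\infty$, and $\P(\|L_th-h\|>t^{0.28})=O(t^\infty)$.
\end{lemma}

\begin{proof}
We may assume that $\delta t^{-5/8}$ is large and that $L=\cL$ on $[\delta,\infty)^2$.

Suppose that $L_th(2\delta)$ is attained at some $x\le\delta$. Then \eqref{quad} gives
\[
L_th(2\delta)-L_th(\delta)\le\cL(\delta;2\delta)-\cL(\delta;\delta).
\]
Outside the event \eqref{Mbig}, the right side is at most $-\delta^2/4t$. The left side is a Brownian increment, so this has probability at most $Ce^{-c\delta^3/t^2}$. Thus (1) holds at $y=2\delta$, and \eqref{quad} extends it to larger $y$.

Outside events of the same size, $h(x)+\cL(x;\delta)<h(\delta)+\cL(\delta;\delta)$ for all $x\ge2\delta$. By \eqref{quad}, the point $\delta$ then beats every $x\ge2\delta$ for all $y\le\delta$. This is (2).

For large $\delta$, (1) and \eqref{dlshape} give $|L_th(2\delta)-h(2\delta)|\le\delta$ with probability at least $1-Ce^{-c\delta}$. Both functions have Brownian increments, so $\|L_th\|$ has an exponential tail. For the last assertion take $\delta=t^{3/5}$. On $[2\delta,1]$ use (1), \eqref{dlshape} and the Brownian modulus of continuity. On $[0,2\delta]$ use the Brownian increments of $h$ and $L_th$.
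\end{proof}

Fix $b>|u|$. Let $\nu$ be the law of Brownian motion with drift $-b$ and an independent standard Gaussian starting point.

\begin{lemma}\label{dom}
Let $f\sim\nu$, $s\le T$, and $f_s=L_sf$. Then $\E\|f_s\|^2\le C$. Given the increments of $f_s$, the variable $f_s(0)$ has density at most $1$. For every $\eta>0$ and every Borel set $E$ of paths on $[0,1]$, with Wiener measure $\mathsf w(E)$,
\[
\P\big(f_s-f_s(0)\in E\big)\le C_\eta\,\mathsf w(E)^{1-\eta}.
\]
\end{lemma}

\begin{proof}
Write $f(x)=f(0)+h(x)-(u+b)x$. The density bound comes from the Gaussian $f(0)$. On the event in Lemma \ref{loc}(2) with $\delta\ge1$, we have $\|f_s-f(0)-L_sh\|\le2(u+b)\delta$. This gives the moment bound.

For $R\ge2$, let $f^R$ agree with $f$ on $[0,R]$ and have drift $u$ afterwards. By Lemma \ref{loc}(2), $L_sf^R=f_s$ on $[0,1]$ outside an event of probability $Ce^{-cR^2}$. The law of $f^R-f(0)$ has a density with respect to that of $h$, with $L^k$ norm at most $e^{C_kR}$. By H\"older's inequality and stationarity, the probability in question is at most
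\[
e^{C_\eta R}\,\mathsf w(E)^{1-\eta/2}+Ce^{-cR^2}.
\]
Choose $R=2+C\sqrt{\log(1/\mathsf w(E))}$.
\end{proof}

\subsection{Exchanging one slab}

Let $(L',\tilde L')=(\cL^u,\cL^{-u})$, which is $u$-dual by Proposition \ref{lpp}. Let $\W$ be the $\sigma$-finite law of Brownian motion with drift $u$ and Lebesgue-distributed starting point. With Lebesgue starting points, \eqref{dual} becomes an equality of measures on pairs of paths. Define
\[
N_t(f,g)=(\W\otimes\P)\big(h\ge g,\ L_th\le-f\big),
\]
where the inequalities hold on all of $[0,\infty)$. Define $N'_t$ in the same way from $L'$.

\begin{lemma}\label{step}
Let $r,s\le T$. Let $f=L_rf_0$ and $g=\tilde L'_sg_0$ be independent, with $f_0,g_0\sim\nu$. Then for small $t$, uniformly in $r$ and $s$,
\[
\E|N_t(f,g)-N_t'(f,g)|\le Ct^{6/5}.
\]
\end{lemma}

\begin{proof}
Put $\delta=t^{3/5}$ and $\zeta=t^{1/4}$. Couple the fields $L,L'$ of the slab to the same $\cL$. Write $h^+=L_th$, $h'^+=L_t'h$ and $a=h^+(2\delta)$. Let $\mathcal G$ be the event that
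\begin{itemize}
\item $h^+=h'^+$ on $[2\delta,\infty)$;
\item $h^+$ and $h'^+$ are within $\zeta$ of $h$ on $[0,1]$;
\item $h$, $h^+$ and $h'^+$ are within $\zeta$ of $a$ on $[0,4\delta]$.
\end{itemize}
This event does not depend on the overall height. By Lemma \ref{loc} its probability is $1-O(t^\infty)$.

On the event defining $N_t$, the overall height lies in an interval of length at most $\|f\|+\|g\|+|h^+(0)-h(0)|$. The same holds for $N'_t$. So restricting to $\mathcal G$ changes each by $(1+\|f\|+\|g\|)O(t^\infty)$. By Lemma \ref{dom}, at the same cost in expectation, we may assume that $f$ and $g$ oscillate by at most $\zeta$ on $[0,4\delta]$. We now split according to $a$.

\emph{Case 1: $a\le-f(0)-2\zeta$.} Both $h^+$ and $h'^+$ are below $-f$ on $[0,2\delta]$, and they coincide elsewhere. The two events are equal.

\emph{Case 2: $a>-f(0)-2\zeta$ and $a\ge g(0)+2\zeta$.} Now $h\ge g$ holds automatically on $[0,4\delta]$. So the event defining $N_t$ depends only on $a$ and on
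\[
U=(h^+-a)|_{[0,2\delta]},\qquad V=\big((h^+-a)|_{[2\delta,\infty)},\ (h-a)|_{[4\delta,\infty)}\big).
\]
By \eqref{dual}, we may represent $h^+=-k$ and $h=-\tilde L_tk$. Apply Lemma \ref{loc}(1) to $\tilde L$, with $2\delta$ in place of $\delta$. Outside an event of probability $O(t^\infty)$, $V$ is a function of $\tilde L$ and of the increments of $k$ on $[2\delta,\infty)$. These are independent of $U$.

Thus, in total variation, the law of $(U,V)$ is within $O(t^\infty)$ of the product of a Brownian law and the law of $V$. The same is true of the primed variables, with the same Brownian law. Also $V=V'$ on $\mathcal G$. Hence the laws of $(U,V)$ and $(U',V')$ are within $O(t^\infty)$. Since only $a\in[g(0),-f(2\delta)]$ contributes, the two measures differ in this case by $(1+\|f\|+\|g\|)O(t^\infty)$.

\emph{Case 3: $-f(0)-2\zeta<a<g(0)+2\zeta$.} On either event, $g\le h\le-f+\zeta$ on $[0,1]$. So $|f(0)+g(0)|\le4\zeta$, and $a$ lies in an interval of length at most $5\zeta$. Moreover, on $[0,1]$,
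\[
g-g(0)-4\zeta\le h-h(0)\le-(f-f(0))+4\zeta .
\]
For three independent standard Brownian motions, the last event has probability at most $C\zeta^3$, by the Karlin--McGregor formula. By Lemma \ref{dom}, Fubini's theorem and Jensen's inequality, here it has probability at most $C\zeta^{2.8}$. Given the increments, the condition on $f(0)+g(0)$ has probability at most $8\zeta$. This case therefore contributes at most $C\zeta^{4.8}=Ct^{6/5}$.
\end{proof}

\subsection{Conclusion}

Let $t=T/n$ and $s+t+r=T$. Evolve $h\sim\W$ by $L'$ for time $s$, then by $L$ or $L'$ for time $t$, then by $L$ for time $r$. Consider the event that $h\ge g_0$ and that the final profile is at most $-f_0$.

If $\psi$ is the profile at time $s+t$, the second condition says that $\psi(x)+L(s+t,x;T,y)+f_0(y)\le0$ for all $x,y$. By the reversal symmetry in (W1), it takes the form $\psi\le-f$, with $f$ an independent copy of $L_rf_0$.

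If $\varphi$ is the profile at time $s$, then by \eqref{dual} we may take $\varphi\sim\W$ and $h=-\tilde L'_s(-\varphi)$. In the same way, the first condition becomes $\varphi\ge g$, with $g$ an independent copy of $\tilde L'_sg_0$.

The event therefore has measure $\E N_t(f,g)$ or $\E N_t'(f,g)$, according to the field used in the middle slab. Summing Lemma \ref{step} over the $n$ slabs gives
\[
\iint|N_T-N_T'|\,d\nu\,d\nu\le Cn^{-1/5}\longrightarrow0 .
\]

Let $\mathcal X$ be the set of continuous $f$ with $f(x)/x\to-b$, with the distance $\sup|f-f'|/(1+x)$. The measure $\nu$ has full support in $\mathcal X$. For $f,g\in\mathcal X$, the functions $h-g$ and $-f-L_Th$ tend to infinity linearly, and their minima are almost everywhere nonzero. By dominated convergence $N_T$ and $N_T'$ are continuous on $\mathcal X^2$. Hence they are equal there.

The sets $\{(h,\psi):h\ge g,\ \psi\le-f\}$, $f,g\in\mathcal X$, form a $\pi$-system and have finite measure. They exhaust the pairs of paths with asymptotic slope $u$, and generate the Borel sets of that space. So $(h,L_Th)$ and $(h,L'_Th)$ have the same law. It follows that $L_Th\overset d=L'_Th$ for $\W$-almost every $h$.

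By (W2), \eqref{quad} and \eqref{dlshape}, $L(0,x;T,y)/x\to-\infty$ as $x\to\infty$. So the equality in law extends by continuity to every continuous $h$ with asymptotic slope $u$. Decreasing limits extend it to upper semicontinuous functions that equal $-\infty$ off a compact set. Increasing limits then remove this restriction. Proposition \ref{known}(3) completes the proof. \qed

\section{Proof of Theorem \ref{open}}\label{s:open}

Let $H^\ep_-$ and $H^\ep_+$ be the fields on $[0,\infty)$ and $(-\infty,\ell]$ with the same noise and wall parameters as $H^\ep_\square$. Restrict times to $[-T,T]$.

\subsection{Tightness}

Apply \eqref{barrier} and Lemma \ref{barprob} with $J=(0,\ell/3)$ and $J=(2\ell/3,\ell)$, in each slab $[j\tau_1,(j+2)\tau_1]$. Outside an event of limiting probability at most $C\tau_1^{-1}\exp(-c\tau_1^{-4/3})$, for all $\tau\le\tau_1$,
\begin{equation}\label{patch}
H^\ep_\square=H^\ep_-+O(\ep)\ \text{ if }x,y\le\tfrac23\ell,\qquad H^\ep_\square=H^\ep_++O(\ep)\ \text{ if }x,y\ge\tfrac13\ell .
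\end{equation}
This covers all pairs with $|x-y|\le\ell/3$. For a pair not covered, $\ell/2$ lies between $x$ and $y$, and \eqref{quad} gives
\begin{equation}\label{far}
H^\ep_\square(x;y)\le H^\ep_\square(x;\tfrac\ell2)+H^\ep_\square(\tfrac\ell2;y)-H^\ep_\square(\tfrac\ell2;\tfrac\ell2).
\end{equation}
So for $\ep\le\tau\le\tau_1$, the bound \eqref{shape} holds when $|x-y|\le\ell/3$, and for all pairs
\begin{equation}\label{stripup}
H^\ep_\square(p;q)\le M-(x-y)^2/8\tau,
\end{equation}
where $M$ has an exponential tail. Finitely many convolutions give \eqref{apriori}. Tightness and the composition law now follow as in Proposition \ref{tight}. Every limit point satisfies \eqref{stripup} almost surely for small $\tau$, and so is bounded above.

\subsection{Uniqueness of the limit}

\begin{claim}\label{cut}
Let $L$ be a limit point, $\delta=t^{1/3}$ and $w\in[2\delta,\ell-2\delta]$. Consider the restrictions of $L(0,\cdot;t,\cdot)$ to $[0,w-2\delta]^2$ and $[w+2\delta,\ell]^2$. Their joint law is within $O(t^\infty)$, in total variation, of the law of the same restrictions of $\cL^u$ and of an independent reflected copy of $\cL^v$.
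\end{claim}

\begin{proof}
Drive a left half-line equation by the original noise on $[0,w)$ and by fresh noise elsewhere. Drive a right half-line equation by the original noise on $(w,\ell]$ and by other fresh noise. These two are independent. Apply \eqref{barrier} and Lemma \ref{barprob} with $J=(w-2\delta,w)$ and $J=(w,w+2\delta)$. Outside an event of limiting probability $O(t^\infty)$, the two fields agree with $H^\ep_\square$ up to $O(\ep)$ on the two squares. Now apply Theorem \ref{main}.
\end{proof}

Let $L,L'$ be two limit points. Fix pairs $(p_i,q_i)$, $1\le i\le k$, with dyadic times, and a measurable $\phi:[-\infty,\infty)^k\to[-1,1]$. Cut time into slabs of dyadic length $t$. Each $L(p_i;q_i)$ is a maximum over sequences of positions at the cut times. By \eqref{stripup}, an optimal sequence has steps of size $O(\sqrt t)$. So with probability tending to one, we may allow only steps of size at most $\delta=t^{1/3}$.

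We show that, for these restricted maxima, replacing $L$ by $L'$ in one slab changes $\E\phi$ by $O(t^{4/3})$. Summing over slabs then proves $L\overset d=L'$.

Condition on all other slabs. Divide $[0,\ell]$ into $N=\lfloor\ell/8\delta\rfloor$ equal cells. The $i$th value is $\max_jb_{ij}$, where $b_{ij}$ is the maximum over sequences that enter the slab in cell $j$. If the $i$th pair does not cross the slab, let all $b_{ij}$ equal its value. For a set $S$ of cells put
\[
\Phi(S)=\phi\big((\max\nolimits_{j\notin S}b_{ij})_{i\le k}\big).
\]
If $S\ne\emptyset$, apply Claim \ref{cut} at the midpoint of a cell of $S$. It shows that $\E\Phi(S)$ is the same for $L$ and $L'$, up to $O(t^\infty)$.

Choose a uniformly random set $R$ of four cells. Suppose that some cell of $R$ is not among the four best cells for any $i$, with ties broken by a fixed rule. Removing that cell, in addition to at most three others, changes no maximum. Hence
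\[
\sum_{S\subset R}(-1)^{|S|}\Phi(S)=0 .
\]
The supposition fails with probability at most $\binom{4k}4/\binom N4=O(t^{4/3})$. So, up to this error, $\E\Phi(\emptyset)$ is determined by the values $\E\Phi(S)$ with $S\ne\emptyset$. This is what we needed.

\subsection{The stationary measure}

For finite $u,v$ take $A=\ep u-\frac12$ and $B=\ep v-\frac12$. The open KPZ equation has an explicit stationary measure \cite{CK24,BLD22}; see \cite{SY26} for all real parameters. In scaled variables it is the law of $W+X$, where $X$ has density proportional to
\[
\Big(\int_0^\ell e^{-2X(x)/\ep}dx\Big)^{-\ep u}\Big(\int_0^\ell e^{2(X(\ell)-X(x))/\ep}dx\Big)^{-\ep v}.
\]
This converges to \eqref{stat} and is bounded by $C\exp(C\sup|X|)$. Stationarity passes to the limit by Laplace's method. \qed

\section{Proof of Theorem \ref{meas}}\label{s:meas}

We resample whatever randomness sits at the wall, and use the Efron--Stein decomposition \cite{ES81}. An upper bound on influences forces a passage time to be nearly additive in this randomness at small scales. If the randomness were nontrivial, additivity would let us lower the passage time without bound. That is impossible, because a path can avoid the wall. The viewpoint comes from Tsirelson's theory of noises \cite{Tsi04}.

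Let $u$ be finite, and let $\cM$ denote either $\cL$ or $\cL^\infty$. Pass to a further subsequence so that the interval field with $\ell=1$ and parameters $(u,-u)$ also converges, to $L$. By \eqref{stat}, $L$ preserves Brownian motion with drift $u$. We first show that $L$ is a function of $\cM$.

Let $L'$ be a conditionally independent copy of $L$ given $\cM$. The pair $(\cM,L)$ has independent increments in time. So, given $\cM$, the restrictions of $L$ to disjoint slabs are independent, and the conditional law of each depends only on $\cM$ in that slab.

Let $f,g$ be independent Brownian motions with drift $u$. Cut $[0,t]$ into $n$ equal slabs. For $S\subset[n]$, let $L^S$ be the composition that uses $L'$ in the slabs of $S$ and $L$ in the others. Put
\[
G^S=\max_{x,y}\{f(x)+L^S(0,x;t,y)+g(y)\},\qquad G=G^\emptyset,\qquad D=G-\min_SG^S .
\]
Below, the zeroth power of a number means the indicator that it is nonzero.

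\subsection{The cost of avoiding the wall}

\begin{lemma}\label{avoid}
For $k=0,1,2,3$ and $t\le1$, we have $\E D^k\le Ct^{(k+1)/3}+O_n(t^\infty)$, where $C$ does not depend on $n$.
\end{lemma}

\begin{proof}
Applying \eqref{patch} and \eqref{stripup} with a small variable $\tau_1$ shows that each moment of $G$ is bounded by a power of $1/t$. Each $G^S$ has the law of $G$. So we may discard events of probability $O(t^\infty)$.

Rescale height, space and time by $t^{1/3}$, $t^{2/3}$ and $t$. The interval becomes $[0,\Lambda]$ with $\Lambda=t^{-2/3}$, and we must prove $\E D^k\le C\Lambda^{-1/2}$. Let $d(x)$ be the distance from $x$ to the nearer wall.

There is $\Xi\ge1$, independent of $f$ and $g$, with all moments bounded uniformly in $t$ and $n$, such that outside an event of probability $O(t^\infty)$ we have $200\Xi\le\Lambda$ and, for times in $[0,1]$,
\begin{equation}\label{xi}
\begin{gathered}
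L(p;q)=L'(p;q)\quad\text{if }d(x),d(y)\ge\Xi,\\
L(p;q)\le\Xi(1+d(x))^{1/4}-(x-y)^2/8,\qquad L(0,z;1,z)\ge-\Xi(1+d(z))^{1/4}.
\end{gathered}
\end{equation}
Indeed, by \eqref{patch} and Proposition \ref{local}, both $L$ and $L'$ agree with $\cM$ away from the walls. The second line follows from \eqref{patch}, \eqref{far} and \eqref{shape}, the last applied with $\ep t^{-1/3}$ in place of $\ep$.

For a wall $w$, put
\[
\Upsilon_w=\sup_{|x-w|\le\Lambda/2}\frac{|f(x)-f(w)|+|g(x)-g(w)|}{1+|x-w|},\qquad\Upsilon=1+\Upsilon_0+\Upsilon_\Lambda .
\]
The same ratio is at most $2\Upsilon$ on all of $[0,\Lambda]$. Let $\mathcal A_w(a)$ be the event that
\[
(f+g)(z)-(f+g)(w)\le a(1+|z-w|)^{1/4}\qquad\text{for }|z-w|\le\Lambda/2 .
\]

Take an optimal sequence of positions for $G$ at the times $i/n$. If all of them have $d\ge\Xi$, then every $G^S$ is at least $G$, and $D=0$. Otherwise one of them is within $\Xi$ of a wall $w$. Then \eqref{xi} gives
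\[
G\le(f+g)(w)+C(\Xi+\Upsilon)^2 .
\]
Comparing with the choices $x=y=z$ shows that $\mathcal A_w(C(\Xi+\Upsilon)^2)$ occurs.

Now take $z$ at distance $100\Xi$ from $w$. By \eqref{xi}, an optimal sequence for $L(0,z;1,z)$ stays in $\{d\ge\Xi\}$. So $G^S\ge(f+g)(z)+L(0,z;1,z)$ for every $S$, and hence $D\le C(\Xi+\Upsilon)^2$. The lemma now follows from the next claim, by conditioning on $\Xi$ and summing over the integer part of $\Upsilon$.
\end{proof}

\begin{claim}
For $a,m\ge1$, we have $\P(\mathcal A_w(a),\ \Upsilon\ge m)\le Ca^2e^{-cm^2}\Lambda^{-1/2}$.
\end{claim}

\begin{proof}
Take $w=0$. We first follow Novikov \cite{Nov81}. The process $f+g$ has drift $\mu=O(\Lambda^{-1/2})$. Let $W$ be its driftless part, and let $\sigma$ be the first time that $W$ crosses $\psi(z)=a(1+z)^{1/4}+|\mu|z$. Optional stopping and Harris's inequality give
\[
\E\psi(\sigma\wedge z)=\E[\psi(z)-W(z);\,\sigma>z]\ge\P(\sigma>z)\,\E(-W(z))_+ .
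\]
So $F(z)=\sqrt z\,\P(\sigma>z)$ satisfies
\[
F(z)\le C\psi(a^4)+C\int_{a^4}^z\psi'(r)r^{-1/2}F(r)\,dr,\qquad a^4\le z\le\Lambda .
\]
Here $\psi(a^4)\le Ca^2$ and $\int_{a^4}^\Lambda\psi'(r)r^{-1/2}dr\le C$. Gronwall's inequality gives $F\le Ca^2$, a bound that is trivial for $z\le a^4$. Thus $\P(\mathcal A_0(a))\le Ca^2\Lambda^{-1/2}$.

The variable $\Upsilon_\Lambda$ is independent of $\mathcal A_0(a)$ and has a Gaussian tail. For $\Upsilon_0$, we may assume $m$ is large. Stop at the first $x$ where the ratio defining $\Upsilon_0$ reaches $m/3$. This happens in $[j,j+1]$ with probability at most $Ce^{-cm^2(1+j)}$, which suffices for $x\ge\Lambda/4$. For $x<\Lambda/4$, use the strong Markov property and the bound on $F(\Lambda/4)$, with $(a+m)(1+x)$ in place of $a$. Summing over $j$ proves the claim.
\end{proof}

\subsection{Additivity at small scales}

Put $a_k(t)=\E|G-G^{[n]}|^k$, which does not depend on $n$. Lemma \ref{avoid} with $n=1$ and symmetry give
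\begin{equation}\label{ak}
a_k(t)\le Ct^{(k+1)/3},\qquad k=0,1,2,3 .
\end{equation}
Let $\Delta_i=G-G^{\{i\}}$. Evolve $f$ forwards and $g$ backwards to the $i$th slab. Up to constants, the results are independent Brownian motions with drift $u$, independent of that slab. Hence $\Delta_i$ is symmetric and $\E|\Delta_i|^k=a_k(t/n)$.

Condition on $(\cM,f,g)$, and let $G=\sum_{j\ge0}G_j$ be the Efron--Stein decomposition by degree in the $n$ slabs. Then
\[
\tfrac12a_2(t)=\sum_{j\ge1}\E G_j^2,\qquad\tfrac n2a_2(t/n)=\sum_{j\ge1}j\,\E G_j^2 .
\]
Let $t$ and $n$ be powers of $2$. These identities show that $a_2(t)/t$ is nondecreasing as $t\downarrow0$. By \eqref{ak} it has a finite limit. So for fixed $n$,
\[
\sum_{j\ge2}\E G_j^2\le\tfrac12\big(na_2(t/n)-a_2(t)\big)=o(t).
\]

Define $R_S=G-G^S-\sum_{i\in S}\Delta_i$. The terms of degree $0$ and $1$ cancel in $R_S$, so $\E R_S^2=o(t)$. Also $R_S$ vanishes unless changing a single slab changes some $G^{S'}$. By \eqref{ak} with $k=0$, this has probability $O_n(t^{1/3})$. The Cauchy--Schwarz inequality gives $\E|R_S|=o(t^{2/3})$.

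Choosing $S=\{i:\Delta_i>0\}$ shows that
\[
\sum_i(\Delta_i)_+\le D+\max_S|R_S| .
\]
Take expectations and use Lemma \ref{avoid}. We obtain $\frac n2a_1(t/n)\le Ct^{2/3}+o(t^{2/3})$, and so
\[
\limsup_{t\to0}t^{-2/3}a_1(t)\le Cn^{-1/3}.
\]
Since $n$ is arbitrary, $a_1(t)=o(t^{2/3})$. Then $a_2\le(a_1a_3)^{1/2}=o(t)$. By the monotonicity of $a_2(t)/t$, we conclude that $a_2(t)=0$ for every $t=2^{-j}$.

Thus $L$ and $L'$ give the same maximum for almost every $(f,g)$. By continuity they do so for all continuous $f,g$, and hence $L(0,\cdot;t,\cdot)=L'(0,\cdot;t,\cdot)$. Time shifts, composition and continuity give $L=L'$. So $L$ is measurable with respect to $\cM$.

\subsection{Conclusion}

By \eqref{patch}, Proposition \ref{local} and the Borel--Cantelli lemma, the following holds in all short enough dyadic slabs of a bounded time interval. We have $\cL^u=L$ for $x,y\le\frac23$, and $\cL^u=\cM$ for $x,y\ge\frac13$. By \eqref{shape}, optimal sequences for $\cL^u(p;q)$ eventually have all steps shorter than $\frac13$. So $\cL^u$ is determined by $L$ and $\cM$, and hence by $\cM$.

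For $u=\infty$, include the fields $\cL^1,\cL^2,\dots$ in the joint limit. They decrease, they dominate $\cL^\infty$, and their laws converge to its law. So they converge to $\cL^\infty$ almost surely at each pair of points. Hence $\cL^\infty$ is also a function of $\cL$. \qed

\begin{thebibliography}{BBCW18}
\bibitem[ACS26]{ACS26} A. Aggarwal, I. Corwin and D. Schmid. Periodic directed landscape. arXiv:2607.18104.
\bibitem[AJRS22]{AJRS22} T. Alberts, C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.
\bibitem[BBCS18]{BBCS18} J. Baik, G. Barraquand, I. Corwin and T. Suidan. Pfaffian Schur processes and last passage percolation in a half-quadrant. \emph{Ann. Probab.} 46 (2018).
\bibitem[BBCW18]{BBCW18} G. Barraquand, A. Borodin, I. Corwin and M. Wheeler. Stochastic six-vertex model in a half-quadrant and half-line open asymmetric simple exclusion process. \emph{Duke Math. J.} 167 (2018).
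\bibitem[BCS06]{BCS06} M. Bal\'azs, E. Cator and T. Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. \emph{Electron. J. Probab.} 11 (2006).
\bibitem[BFO20]{BFO20} D. Betea, P. Ferrari and A. Occelli. Stationary half-space last passage percolation. \emph{Comm. Math. Phys.} (2020).
\bibitem[BLD22]{BLD22} G. Barraquand and P. Le Doussal. Steady state of the KPZ equation on an interval and Liouville quantum mechanics. \emph{Europhys. Lett.} 137 (2022).
\bibitem[BR01]{BR01} J. Baik and E. Rains. The asymptotics of monotone subsequences of involutions. \emph{Duke Math. J.} 109 (2001).
\bibitem[BSS14]{BSS14} R. Basu, V. Sidoravicius and A. Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.
\bibitem[CG20a]{CG20a} I. Corwin and P. Ghosal. Lower tail of the KPZ equation. \emph{Duke Math. J.} 169 (2020).
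\bibitem[CG20b]{CG20b} I. Corwin and P. Ghosal. KPZ equation tails for general initial data. \emph{Electron. J. Probab.} 25 (2020).
\bibitem[CK24]{CK24} I. Corwin and A. Knizel. Stationary measure for the open KPZ equation. \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem[CS18]{CS18} I. Corwin and H. Shen. Open ASEP in the weakly asymmetric regime. \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem[DOV22]{DOV22} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).
\bibitem[DS25]{DS25} S. Das and C. Serio. The half-space KPZ line ensemble and its scaling limit. Preprint, 2025.
\bibitem[DV21]{DV21} D. Dauvergne and B. Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08223.
\bibitem[DZ24]{DZ24} D. Dauvergne and L. Zhang. Characterization of the directed landscape from the KPZ fixed point. Preprint, 2024.
\bibitem[DZ26]{DZ26} D. Dauvergne and L. Zhang. The directed landscape in half-space. arXiv:2604.10020.
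\bibitem[EJS20]{EJS20} E. Emrah, C. Janjigian and T. Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. arXiv:2004.04285.
\bibitem[ES81]{ES81} B. Efron and C. Stein. The jackknife estimate of variance. \emph{Ann. Statist.} 9 (1981).
\bibitem[GT24]{GT24} Y. Gu and R. Tao. Fluctuation exponents of the half-space KPZ at stationarity. arXiv:2410.01653.
\bibitem[IMS22]{IMS22} T. Imamura, M. Mucciconi and T. Sasamoto. Solvable models in the KPZ class: approach through periodic and free boundary Schur measures. arXiv:2204.08420.
\bibitem[Kim21]{Kim21} Y. H. Kim. The lower tail of the half-space KPZ equation. \emph{Stochastic Process. Appl.} 142 (2021).
\bibitem[KR80]{KR80} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10 (1980).
\bibitem[Nov81]{Nov81} A. Novikov. On estimates and the asymptotic behavior of nonexit probabilities of a Wiener process to a moving boundary. \emph{Math. USSR-Sb.} 38 (1981).
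\bibitem[Par19]{Par19} S. Parekh. The KPZ limit of ASEP with boundary. \emph{Comm. Math. Phys.} 365 (2019).
\bibitem[Par22]{Par22} S. Parekh. Ergodicity results for the open KPZ equation. arXiv:2212.08248.
\bibitem[QS23]{QS23} J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem[SY26]{SY26} D. Schmid and Z. Yang. Stationary measures of the open KPZ equation: a short proof. arXiv:2610.37618.
\bibitem[Tsi04]{Tsi04} B. Tsirelson. Nonclassical stochastic flows and continuous products. \emph{Probab. Surv.} 1 (2004).
\bibitem[Wu23]{Wu23} X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.
\bibitem[Zha24]{Zha24} Xincheng Zhang. TASEP in half-space. Preprint, 2024.
\bibitem[Zha26]{Zha26} Xinyi Zhang. Bulk directed landscape convergence and phase transitions in half-space models. arXiv:2602.23549.
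\end{thebibliography}

\end{document}
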